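\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\p}{\partial}
\newcommand{\vk}{\varkappa}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Bounded solutions of the nonlinear Schr\"odinger equation]
{Dispersive focusing and non-uniqueness of bounded solutions for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

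\begin{abstract}
Bounded solutions of the Korteweg-de Vries equation are determined by their initial data. We show that this is false for the nonlinear Schr\"odinger equation in every dimension $d\ge2$, for every odd power and both signs. Each Schwartz datum, zero included, has infinitely many bounded solutions which are continuous up to $t=0$, smooth for $t>0$, and tend to zero at spatial infinity. The mechanism is that of dispersive blow-up: free waves arrive from far away and focus, and the Duhamel term does not disturb the focusing. At the focus they create slower waves, and this is repeated infinitely many times.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{The model}
We consider the initial value problem (IVP) for the nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{IVP}
\begin{cases}
i\p_tu+\Delta u=f(u):=\pm|u|^{p-1}u,\qquad x\in\R^d,\ 0<t\le T,\\
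u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $p=2m+1\ge3$ is an odd integer.

Since the work of Kato \cite{Ka}, it is customary to ask whether solutions are unique in a given class without any auxiliary condition. The class $L^\infty$ is a natural one. The nonlinearity is Lipschitz on its bounded sets, and it contains the periodic, almost periodic and step-like solutions. On a torus, uniqueness of bounded solutions follows at once from Gronwall's inequality in $L^2$. On $\R^d$ that argument is unavailable, and it cannot simply be localized, because short waves travel arbitrarily fast.

For the Korteweg-de Vries (KdV) equation, Chapouto, Killip and Vi\c{s}an overcame this difficulty by means of the Lax operator.

\begin{thmA}[\cite{CKV}]
Let $I$ be an open interval. Two bounded, weak-$*$ continuous distributional solutions of the KdV equation on $I\times\R$ which agree at one time agree at all times.
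\end{thmA}

The theory of \eqref{IVP} with non-decaying data has been developed in smaller classes. Dodson, Soffer and Spencer \cite{DSS} studied lattice and regularized versions of the equation. Zhao \cite{Zh} proved local well-posedness in spaces which contain the functions with more than $d$ bounded derivatives, and compared the resulting uniqueness statement with Theorem A. Global flows for the cubic equation on the line were constructed in \cite{Kl,KWXZ}.

In the opposite direction, Christ \cite{Ch} and Peng \cite{Pe} found non-unique solutions of the periodic cubic NLS equation; see also \cite{GMPR} for the generalized KdV equation. Those solutions are so rough that the nonlinearity has to be given a generalized meaning. Smooth null solutions of Tychonoff type exist for the linear Schr\"odinger equation, but they are not tempered; for the KdV equation see \cite{CK}. To our knowledge, it was not known whether bounded solutions of \eqref{IVP} are unique, even if they are classical and vanish at infinity.

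\subsection{Main results}
We show that they are not, in all dimensions $d\ge2$. In fact the datum puts essentially no constraint on a bounded solution. By a \emph{classical solution} we mean a function
\[
u\in C([0,T];C_0(\R^d))\cap C^\infty((0,T]\times\R^d)
\]
which satisfies \eqref{IVP} pointwise. Here $C_0$ is the space of continuous functions tending to zero at infinity, with the supremum norm.

\begin{thm}\label{MT}
Let $d\ge2$, $T>0$ and $0<\varepsilon<T$. Let $u_0\in\Sc(\R^d)$, and let $v\in C([0,T];\Sc(\R^d))$ be any solution of the equation in \eqref{IVP}, with any initial value. Then the IVP \eqref{IVP} with datum $u_0$ has a classical solution $u$ such that
\[
\sup_{\varepsilon\le t\le T}\|u(t)-v(t)\|_\infty\le\varepsilon .
\]
In particular, for every $u_0\in\Sc(\R^d)$ there are infinitely many classical solutions on $[0,T]$.
\end{thm}

This holds even if the Schwartz solution with datum $u_0$ blows up before time $T$. Smallness does not restore uniqueness.

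\begin{thm}\label{MT0}
Let $d\ge2$ and $T,\varepsilon>0$. The IVP \eqref{IVP} with $u_0=0$ has a classical solution with $0<\sup|u|\le\varepsilon$.
\end{thm}

\begin{remark}
If a bounded solution belongs to $L^p_tL^{2p}_x$, then Duhamel's formula puts it in $C_tL^2_x$, and it equals the Schwartz solution as long as the latter exists. So our solutions decay slowly. We do not claim that they are smooth at $t=0$. The proof does not cover $d=1$, or powers which are not odd integers.
\end{remark}

\subsubsection{Dispersive focusing}
The starting point is the dispersive blow-up of Bona and Saut \cite{BS1,BS2}, in the form used by Bona, Ponce, Saut and Sparber \cite{BPSS} and by Linares and Palacios \cite{LP}. One superposes free waves which focus at prescribed places and times. One then shows that the Duhamel term cannot undo the focusing; in \cite{LP} this relies on persistence of decay.

We use focusing to amplify a wave rather than to make it singular. Consider a fast wave of size $a$ at its focus, made of many beams. A resonant part of the nonlinearity acts there as a source of size almost $a^p$, and the rest of the Duhamel term is harmless. Shortly before the focal time the beams are separated, and each has size at most $aM^{-1/2}$, where $M$ measures their number. They can therefore be created by a source much \emph{weaker} than the one they produce. That source is supplied by still faster waves at an earlier time, and so on.

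Several other ideas are borrowed. The resonances are the rectangles of \cite{CKSTT}. Multiphase geometric optics for \eqref{IVP} in the Wiener algebra, including the creation of the zero mode, is due to Carles, Dumas and Sparber \cite{CDS}. Replacing a force by rapidly alternating resonant interactions is the method of Agrachev and Sarychev \cite{AS,Sa}, and Step 8 below is in the spirit of Coron's return method \cite{Co}. Sending an error to ever higher frequencies is familiar from \cite{Ch} and from convex integration \cite{DS}. The random signs come from Salem and Zygmund \cite{SZ}.

\subsection{Notation}
We write $L=i\p_t+\Delta$. Let $\B$ be the algebra of functions $g=\int e^{ix\cdot\xi}\,d\nu(\xi)$, with $\nu$ a finite measure, and let $\|g\|$ be the total variation of $\nu$. Let $\A\subset\B$ be the ideal of those $g$ with $d\nu=\hat g\,d\xi$, $\hat g\in L^1$. Thus $\Sc\subset\A\subset C_0$ and $\|g\|_\infty\le\|g\|$. The norm $\|\cdot\|$ is invariant under $e^{it\Delta}$, modulations, and invertible affine changes of variables.

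We identify $\R^2$ with the $(x_1,x_2)$-plane in $\R^d$. All rotations act in this plane, and all balls are closed. We fix a radial non-increasing $\alpha\in C_c^\infty(\R^{d-1})$ with $\alpha=1$ for $|y|\le1$ and $\alpha=0$ for $|y|\ge2$. We also fix a smooth $\theta\ge0$, supported in $[\frac14,\frac34]$, which increases to $1$ and then decreases.

\subsection{Organization of this paper}
Section 2 contains the stability and localization estimates. In Section 3 we build the focusing waves and compute the sources they produce. Section 4 is devoted to the inductive step. Theorems \ref{MT} and \ref{MT0} are proved in Section 5.

\section{Preliminaries}

\subsection{Stability and persistence}
A \emph{nonlinearity} is a polynomial
\[
N(t,\phi)=\sum_{i+l\le p}n_{il}(t,x)\,\phi^i\bar\phi^l .
\]
We require $n_{00}$ to be piecewise continuous in $t$ with values in $\Sc$. The other coefficients and all their $x$-derivatives must be piecewise continuous with values in $\B$.

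\begin{lem}\label{stab}
Let $X=\A$, or $X=H^s$ with $s>d/2$ an integer. Let $I$ be a compact interval, $t_0\in I$, $\phi\in\Sc$ and $\tilde u\in C(I;X)$. Define the defect of $\tilde u$ by
\[
\mathfrak d=\sup_{t\in I}\Big\|\tilde u(t)-e^{i(t-t_0)\Delta}\phi+i\int_{t_0}^te^{i(t-t')\Delta}N(t',\tilde u(t'))\,dt'\Big\|_X .
\]
There is $C$ such that, if $C\mathfrak d\le1$, the problem $Lu=N(t,u)$, $u(t_0)=\phi$ has a solution $u\in C(I;\Sc)$ with $\sup_I\|u-\tilde u\|_X\le C\mathfrak d$. Apart from $d,p,s$, the constant depends only on upper bounds for $|I|$, for $\sup_I\|\tilde u\|_X$, and for the $n_{il}$ with $i+l\ge1$, measured in $\B$ if $X=\A$ and in $W^{s,\infty}$ if $X=H^s$.
\end{lem}

\begin{proof}
The group is isometric on $X$, and $N$ is Lipschitz on bounded subsets of $X$. The contraction principle and Gronwall's inequality give $u\in C(I;X)$ and the estimate. Since $u$ is bounded, the tame product estimate propagates every Sobolev norm. Finally,
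\[
\tfrac{d}{dt}\|\langle x\rangle^ju\|_2\le C_j\big(\|\langle x\rangle^{j-1}\nabla u\|_2+\|\langle x\rangle^ju\|_2+1\big),
\]
and $\|\langle x\rangle^{j-1}\nabla u\|_2\le C_j(\|\langle x\rangle^ju\|_2+\|u\|_{H^j})$ by interpolation. Applied first with truncated weights, as in \cite{NP}, these bounds show that decay persists.
\end{proof}

The same arguments apply to finite systems with additional constant transport terms. For $N=f$ they give two further facts. First,
\begin{equation}\label{small}
\|\phi\|\le r,\quad 2^pr^{p-1}|I|\le1\quad\Longrightarrow\quad u\text{ exists on $I$ and }\sup_I\|u\|\le2r.
\end{equation}
Second, $\|u(t)\|_{H^s}\le C\|\phi\|_{H^s}$, with $C$ depending only on $s$, $|I|$ and $\sup|u|$.

\subsection{Localization}

\begin{lem}\label{loc}
For large $\lambda$, let $U_\lambda\in C([0,T];\Sc)$ be uniformly bounded solutions of $LU=f(U)$. Assume that $\supp U_\lambda(T)\subset\Sigma_\lambda$ and that $\|U_\lambda(T)\|_{H^s}=O(\lambda^{1/2})$ for every $s$. Put $\Omega_\epsilon=\{\dist(x,\Sigma_\lambda)\ge\epsilon\lambda\}$. Then, for all $\epsilon>0$ and all $\gamma$,
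\begin{equation}\label{locest}
\sup_t\|U_\lambda(t)\|_{L^2(\Omega_\epsilon)}=O(\lambda^{-\gamma}).
\end{equation}
\end{lem}

\begin{proof}
All Sobolev norms are $O(\lambda^{1/2})$ on $[0,T]$, so \eqref{locest} holds for $\gamma=-\frac12$. Suppose it holds for some $\gamma$ and all $\epsilon$. Interpolation with a high Sobolev norm gives $\|\nabla U_\lambda\|_{L^2(\Omega_\epsilon)}=O(\lambda^{-\gamma+1/2})$ for all $\epsilon$. Choose $0\le\chi\le1$ supported in $\Omega_{\epsilon/2}$, equal to $1$ on $\Omega_\epsilon$, with $\nabla\chi=O(\lambda^{-1})$. Then
\[
\Big|\frac d{dt}\int\chi|U_\lambda|^2\Big|\le2\int|\nabla\chi||U_\lambda||\nabla U_\lambda|=O(\lambda^{-2\gamma-1/2}).
\]
Integrating from $T$, we obtain \eqref{locest} with $\gamma+\frac14$.
\end{proof}

\section{Construction of the focusing waves}

\subsection{The linear equation}
Given positive integers $n_1,\dots,n_M$ and $n_1',\dots,n_M'$, put
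\[
K_1=\{(n_i,0)\},\quad K_2=\{(0,n_j')\},\quad K_3=\{(n_i,n_j')\},\quad K=K_1\cup K_2\cup K_3 .
\]
We order $K_1$ and $K_2$ by length, and $K_3$ by slope. Given signs $\epsilon_i,\epsilon_j'$ and $\vk>0$, let $c_k$ be equal to $\vk\epsilon_i$, $\vk\epsilon_j'$ and $\vk^2\epsilon_i\epsilon_j'$ on these three sets respectively. Let $E_k$ denote the free wave $e^{ik\cdot x-i|k|^2t}$, regarded as a function on an auxiliary torus $\T^3=(\R/2\pi\Z)^3$. The mean over this torus is written $\langle\cdot\rangle$.

\begin{lem}\label{flat}
There is $C=C(p)$ such that, for all large $M$ and $\vk=(CM\log M)^{-1/2}$, the integers and signs can be chosen with the following properties.
\begin{enumerate}
\item[(a)] No two elements of $K_3$ are parallel.
\item[(b)] Let $\gamma\in\Z^M$ with $\sum|\gamma_i|\le p$. If $\sum\gamma_in_i=0$, then $\sum\gamma_i=0$. If $\sum\gamma_i=1$ and $(\sum\gamma_in_i)^2=\sum\gamma_in_i^2$, then $\gamma$ is a standard basis vector. The same holds for the $n_j'$.
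\item[(c)] $|\sum_{k\in S}c_kE_k|\le1$ on $\T^3$ for every interval $S$ of $K_1$, $K_2$ or $K_3$.
\end{enumerate}
\end{lem}

\begin{proof}
We take all the integers in $[pD,(p+1)D)$, with $D=M^{p+5}$. This gives the first assertion of (b). Property (a) and the rest of (b) ask that $O(M^4+M^p)$ quadratic polynomials do not vanish. None of them is identically zero, since a vector with $\sum\gamma_i=1$ which is not a basis vector has two nonzero entries. Their product has degree less than $D$, so it is nonzero at some point of the grid.

Now choose the signs at random, and let $q=\log M$. A polynomial of degree $j$ in independent signs has $L^q$ norm at most $q^{j/2}$ times its $L^2$ norm \cite[Theorem 9.21]{OD}. So at each point of $\T^3$, each sum in (c) has $L^q$ norm at most $\max\{(qM\vk^2)^{1/2},qM\vk^2\}=C^{-1/2}$. There are $O(M^4)$ sums, and they are trigonometric polynomials of degree $M^{O(1)}$. By Nikolskii's inequality, the supremum of each is at most $M^{O(1)/q}$ times its $L^q(\T^3)$ norm. Hence the largest supremum has expectation at most $M^{O(1)/q}C^{-1/2}$. This is less than $1$ if $C$ is large.
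\end{proof}

Let $\psi_j=\sum_{K_j}c_kE_k$ for $j=1,2$. Then $\Psi:=\sum_Kc_kE_k=\psi_1+\psi_2+\psi_1\psi_2$. Set
\[
\mu_{il}=\langle\Psi^i\bar\Psi^l\rangle\int_0^1\theta^{i+l}\quad(i+l\le p),\qquad \mu=\mu_{m+1,m}.
\]
By (b), only monomials of the form $|\psi_1|^{2j}|\psi_2|^{2j'}$ contribute to these means. One of those which occur in $\mu$ is $|\psi_1|^{2m}|\psi_2|^2$. Its mean is at least $(M\vk^2)^{m+1}$, by Parseval's identity and Jensen's inequality at each fixed time. Therefore
\begin{equation}\label{mu}
0\le\mu_{il}=\mu_{li}\le3^p,\qquad \mu\ge c\,(\log M)^{-m-1}.
\end{equation}
The gain from focusing is expressed by the fact that $\vk$ is much smaller than $\mu$.

\subsection{Arrangements of beams}
Given a ball $B=B(x_0,r)$ and a rotation $\rho$, the \emph{star} of $(B,\rho)$ is the union of the lines $x_0+\R\rho k$, $k\in K$. Let $X(B,\rho)$ be its closed $2r$-neighborhood in $\R^d$. A finite, possibly empty, family $(B_j,\rho_j)$ is an \emph{arrangement} if, with $X_j=X(B_j,\rho_j)$:
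\begin{itemize}
\item lines of different stars are never parallel;
\item $X_i\cap B_j=\emptyset$ for $i\ne j$;
\item no point belongs to five of the sets $X_j$.
\end{itemize}
By the first condition the sets $X_i\cap X_j$, $i\neq j$, are compact. Hence all three conditions survive small independent rotations of the stars.

\begin{lem}\label{geom}
Let $F\subset\R^2\setminus\{0\}$ be finite. There is $\eta>0$ such that for every $Q$ there is $\Lambda_0$ with the following property. If $R_1,\dots,R_Q$ are nonzero real numbers and $|R_{\nu+1}|\ge\Lambda_0|R_\nu|$, then the dilated balls $R_\nu B(q,\eta)$, $q\in F$, $\nu\le Q$, form an arrangement for suitable rotations. Moreover, its sets $X_j$ do not meet $B(0,\eta|R_1|)$.
\end{lem}

\begin{proof}
Choose stars $S_q$ centered at the points $q\in F$, one after another. By avoiding finitely many angles each time, we can ensure that $S_q$ contains no other point of $F\cup\{0\}$, that no three stars meet, and that no line of $S_q$ is parallel to a line of another star or to a vector of $F$. For small $\eta$ the following then hold, and continue to hold if the stars are slightly rotated about their centers:
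\begin{enumerate}
\item the $2\eta$-neighborhood of $S_q$ misses $B(q',\eta)$ for $q'\in F\cup\{0\}$, $q'\ne q$;
\item no three of these neighborhoods meet;
\item $\dist(S_q-q,F)\ge2\eta$.
\end{enumerate}
Given $Q$, choose such perturbations $S_{\nu,q}$, $\nu\le Q$, with no parallel lines in different stars. Let $Y_\nu$ be the union over $q$ of their $2\eta$-neighborhoods, dilated by $R_\nu$.

Let $\nu<\nu'$ and let $\Lambda_0$ be large. By (1), $Y_{\nu'}$ misses $B(0,\eta|R_{\nu'}|)$, which contains the balls of index $\nu$. The set $Y_\nu$ lies within $C|R_\nu|$ of $\bigcup_q(S_{\nu,q}-q)$, so by (3) it misses the balls of index $\nu'$. By transversality $Y_\nu\cap Y_{\nu'}\subset B(0,C|R_{\nu'}|)$, with $C$ independent of the $R$'s. This ball misses $Y_{\nu''}$ for $\nu''>\nu'$. So a point lies in at most two sets $Y_\nu$, and by (2) in at most four sets $X_j$.
\end{proof}

\subsection{The averaged nonlinearity}
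Fix an amplitude $a>0$. A \emph{configuration} $\sigma$ is an arrangement together with a plane wave $z_j=e^{i\vartheta_j+i\xi_j\cdot x}$ for each of its balls $B_j=B(x_j,r_j)$. Factor $z_j=z_j'z_j''$ into plane waves, where $z_j'$ is constant in the direction $\rho_je_1$ and $z_j''$ depends only on $x\cdot\rho_je_1$. For $k\in K$ define
\[
g_{j,k}(x)=\alpha\Big(\frac{(x-x_j)^\perp}{r_j}\Big)\times
\begin{cases}z_j'(x),&k\in K_1,\\ z_j''(x),&k\in K_2,\\ 1,&k\in K_3,\end{cases}
\]
where $\perp$ is the projection orthogonal to $\rho_jk$. This function is constant in the direction $\rho_jk$, it is supported in $X_j$, and $\|g_{j,k}\|=\|\alpha\|$. Using an independent copy of $\T^3$ for each $j$, set
\begin{equation}\label{Nsigma}
N_\sigma(\phi)=\int_0^1\Big\langle f\Big(\phi+a\,\theta(t')\sum_{j,k}c_k\,g_{j,k}\,E_k^{(j)}\Big)\Big\rangle\,dt'.
\end{equation}

Consider a monomial with nonzero mean in the expansion of \eqref{Nsigma}. For fixed $j$, let $q_1,q_2,q_3$ count its factors from $K_1,K_2,K_3$, a conjugated factor being counted as $-1$. By Lemma \ref{flat}(b), $q_1=q_2=-q_3$. So the monomial depends on $z_j',z_j''$ only through $z_j^{q}$, where $q=q_1+q_2+q_3$. If it has no factor $\phi$ or $\bar\phi$, these exponents add up to $1$ as $j$ varies. One of them is then nonzero, so the monomial contains two perpendicular beams and has compact support. Thus $N_\sigma$ is a nonlinearity.

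Given an arrangement and functions $Z_j\in\Sc$ with $\|Z_j\|\le\frac12$, choose the pairs $(\vartheta_j,\xi_j)$ independently, with the probability laws
\begin{equation}\label{law}
2\big(|\hat Z_j(\xi)|+\operatorname{Re}(e^{-i\vartheta}\hat Z_j(\xi))\big)\frac{d\vartheta}{2\pi}\,d\xi+(1-2\|Z_j\|)\frac{d\vartheta}{2\pi}\,\delta_0(d\xi).
\end{equation}
Let $\overline N$ be the expectation of $N_\sigma$. It is obtained by replacing $z_j^{q}$ with $Z_j$ for $q=1$, with $\bar Z_j$ for $q=-1$, and with $0$ for $|q|\ge2$. The following properties are immediate.
\begin{enumerate}
\item[(N1)] The $\B$ norms of the coefficients of $\overline N$ are bounded in terms of $a$, $M$ and the number of balls.
\item[(N2)] $\overline N=f$ outside $\bigcup X_j$, and $\overline N(0)=0$ wherever all the $Z_j$ vanish.
\item[(N3)] On $B_j$ we have $\overline N(\phi)=P(\phi,Z_j)$.
\end{enumerate}
Here
\[
P(\phi,Z)=P^0(\phi)+ZP^+(\phi)+\bar ZP^-(\phi),
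\]
and $P^0,P^+,P^-$ are the sums of the terms
\[
\pm\binom{m+1}i\binom ml\mu_{il}\,a^{i+l}\phi^{m+1-i}\bar\phi^{m-l}
\]
with $i-l=0,1,-1$ respectively. The sign is that of $f$.

Observe that $P^+$ is real. Since $\binom{m+1}{l+1}\binom ml\ge\binom{m+1}l\binom m{l+1}$, it follows from \eqref{mu} that $|P^+|-|P^-|\ge\mu a^p$. Hence, for $\phi,H\in\Sc$, the equation $ZP^+(\phi)+\bar ZP^-(\phi)=H$ has the unique solution
\begin{equation}\label{Z}
Z=\frac{P^+(\phi)H-P^-(\phi)\bar H}{P^+(\phi)^2-|P^-(\phi)|^2}\in\Sc .
\end{equation}

\begin{lem}\label{solve}
There is $c_*=c_*(p)\in(0,3^{-p})$ with the following property. If $\phi,H\in\Sc$, $\|\phi\|\le c_*\mu a$ and $\|H\|\le c_*\mu a^p$, then the solution $Z\in\Sc$ of $P(\phi,Z)=H$ satisfies $\|Z\|\le\frac12$. It vanishes wherever $\phi$ and $H$ both vanish.
\end{lem}

\begin{proof}
The polynomials $P^0$, $P^-$ and $P^+\mp\mu a^p$ have no constant term, so at $\phi$ their norms are at most $Cc_*\mu a^p$. The equation gives $\|Z\|\le c_*+Cc_*(1+\|Z\|)$. The last assertion follows from \eqref{Z}, with $H-P^0(\phi)$ in place of $H$.
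\end{proof}

\section{The inductive step}

Fix $u_0\in\Sc$ and $0<\tau_1\le\min\{1,T/4\}$. Put $\tau_n=4^{1-n}\tau_1$ and $J_n=[\tau_n,3\tau_n]$. At level $n$ we use the objects of Section 3 with parameters $M_n,a_n$, and we write $\vk_n,\mu_n$ accordingly.

\begin{defn}
A \emph{solution of level $n$} is a function $v\in C([0,T];\Sc)$ with $v(0)=u_0$ and $Lv=N(t,v)$, where $N=f$ outside $J_n$. The interval $J_n$ must be a finite union of intervals on each of which $N$ has one of two forms:
\begin{enumerate}
\item[(I)] $N=\overline N$, for a fixed arrangement and functions $Z_j(t)$;
\item[(II)] $N=(1-\beta)f+\beta P(\cdot,Z(t))$, with a constant $\beta\in(0,1]$.
\end{enumerate}
The functions $Z_j(t)$ and $Z(t)$ are continuous into $\Sc$ on the closed subinterval, and their norms $\|\cdot\|$ are at most $\frac12$.
\end{defn}

\begin{prop}\label{step}
There is $C_*=C_*(d,p)$ with the following property. Suppose that $a_{n+1}\le1$ and
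\begin{equation}\label{param}
C_*(1+T)\,a_n\vk_n\le c_*\,\tau_{n+1}\,\mu_{n+1}\,a_{n+1}^p .
\end{equation}
Then for every solution $v$ of level $n$ there is a solution $v'$ of level $n+1$ such that
\begin{align}
\|v'(t)-v(t)\|_\infty&\le C_*a_n, &&0\le t\le T,\label{est1}\\
\|v'(t)-v(t)\|_\infty+\|v'(t)-v(t)\|_{C^n(|x|\le n)}&\le C_*a_n\vk_n, &&4\tau_n\le t\le T.\label{est2}
\end{align}
\end{prop}

\begin{proof}
We drop the index $n$, and mark objects of level $n+1$ with a prime. Let $s=n+d$. The letter $C_0$ denotes constants which depend only on $d$ and $p$. We shall choose, in this order, a finite set of configurations, a short time $\delta$, some small angles and a small $\beta$, a large ratio $\Lambda$, and a large frequency $\lambda$.

\medskip
\noindent\emph{Step 1. Reduction to finitely many configurations.}
We modify $N$ three times.

First, in (II) we replace $P(\cdot,Z)$ by the nonlinearity $\overline N$ associated with $Z$ and a single ball $B(0,r)$, where $r\to\infty$. The two agree on the ball, and every term of either contains a Schwartz factor $v$, $\bar v$, $Z$ or $\bar Z$. Second, we replace the functions $Z,Z_j$ by step functions of time. Since $f$ corresponds to the empty configuration, $N$ is now piecewise an expectation of $N_\sigma$. Third, we replace the laws involved by finitely supported laws with rational weights, which converge weakly and have bounded moments of order $s+1$. This is possible because \eqref{law} has moments of all orders. In this last approximation the coefficients converge in $C^s_{\rm loc}$, and the constant terms have a fixed compact support.

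In each of the three approximations the coefficients stay bounded in $W^{s,\infty}$, and the $H^s$ defect of the preceding solution tends to zero. We apply Lemma \ref{stab} after each of them. We obtain $\tilde v\in C([0,T];\Sc)$, as close to $v$ in $C([0,T];H^s)$ as we wish, with
\[
L\tilde v=\tilde N(t,\tilde v),\qquad\tilde v(0)=u_0 .
\]
Here $\tilde N=f$ outside $J$. On each of finitely many subintervals of $J$, $\tilde N$ is the arithmetic mean of $N_\sigma$ over a finite list of configurations.

Let $F$ be the union of the sets $\rho K$, over all rotations $\rho$ in these lists. Let $\eta$ be given by Lemma \ref{geom} for this $F$ and for stars of level $n+1$.

\medskip
\noindent\emph{Step 2. The profiles.}
Divide $J$ into windows of equal length $\delta$. Assign configurations to consecutive windows by running cyclically through the list in force at the left endpoint. A \emph{pulse} is a window together with one ball of its configuration. Number the pulses $\nu=1,\dots,Q$. Each has a window $I_\nu=[t_\nu,t_\nu+\delta)$, a rotation $\rho_\nu$, and functions $g_{\nu,k}$. Put $\theta_\nu(t)=\theta((t-t_\nu)/\delta)$.

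For given $\nu$ and $k$, let $e=\rho_\nu k/|k|$, and let $y$ be the projection of $x$ on $e^\perp$. Thus $g_{\nu,k}$ is a function of $y$. We define profiles $W_k=W_{\nu,k}(t,y,h)$, $h\in\R$, by
\begin{equation}\label{prof}
\begin{cases}
i(\p_t+2|k|\p_h)W_k+\Delta_yW_k=G_kW_k,\\[2pt]
W_k(t_\nu,y,h)=a\,c_k\,g_{\nu,k}(y)\,\theta_\nu\big(t_\nu-\frac h{2|k|}\big).
\end{cases}
\end{equation}
Here $G_kW_k$ is the sum of those monomials of $f(\sum_{k'\parallel k}W_{k'})$ which equal $W_k$ times a product of factors $|W_{k'}|^2$. In particular $G_k$ is real. So the $L^2_y$ norm of $W_k$ is constant along the lines $h-2|k|t=\text{const}$, and
\begin{equation}\label{supp}
W_k(t,y,h)=0\quad\text{unless}\quad h\in2|k|\,(t-\supp\theta_\nu).
\end{equation}

For distinct parallel $k$ these sets are disjoint once $|t-t_\nu|\ge C_1\delta$, where $C_1=C_1(M)$. For such times the system decouples and $G_kW_k=f(W_k)$. The data have norm at most $a\vk\|\alpha\|\|\theta\|$ in $\A(\R^d_{y,h})$. If $\delta$ is small, this bound at most doubles on $|t-t_\nu|\le C_1\delta$. Beyond that interval we use \eqref{small}, which applies by \eqref{param}. So the profiles exist on $[0,T]$, are Schwartz in $(y,h)$, and satisfy
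\begin{equation}\label{Wsmall}
\|W_{\nu,k}(t)\|\le C_0a\vk .
\end{equation}
For large $r$ the space $L^\infty_hH^r_y$ is an algebra on which the linear flow is isometric. The data are bounded in it independently of $\delta$. Duhamel's formula therefore gives
\begin{equation}\label{Wlin}
W_{\nu,k}=a\,c_k\,g_{\nu,k}(y)\,\theta_\nu\Big(t-\frac h{2|k|}\Big)+O(\delta)\quad\text{in }L^\infty_hH^r_y,\qquad|t-t_\nu|\le C_1\delta .
\end{equation}

\medskip
\noindent\emph{Step 3. The slow part.}
Define
\begin{equation}\label{Ndelta}
N^\delta(t,\phi)=\Big\langle f\Big(\phi+\sum_{\nu,k}W_{\nu,k}(t,y,0)\,E_k^{(\nu)}\Big)\Big\rangle .
\end{equation}
By \eqref{supp}, only pulses with $t\in I_\nu$ contribute. In particular $N^\delta=f$ outside $J$. As for $N_\sigma$, each monomial contains $\phi$, $\bar\phi$, or two perpendicular beams. By \eqref{Wlin} the coefficients are bounded in $W^{s,\infty}$ uniformly in $\delta$. Moreover, the mean of $N^\delta(t,\tilde v(t))$ over a window is $N_\sigma(\tilde v)+o(1)$ in $H^s$, where $\sigma$ is the configuration of the window. Summing over complete cycles, and using the continuity of $\tilde v$ and of the group, we find
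\[
\sup_t\Big\|\int_0^te^{-it'\Delta}\big(N^\delta-\tilde N\big)(t',\tilde v(t'))\,dt'\Big\|_{H^s}\longrightarrow0\qquad(\delta\to0).
\]

We fix $\delta$ so small that this defect is small, that $\delta\max_K|k|\le\eta\tau'/8$, and that the errors in \eqref{Wlin}, summed over all beams of one window, are at most $a$ in $L^\infty$.

We make two more changes, each of which has an arbitrarily small effect on the defect. We rotate each pulse, with its profiles, about the origin by a small angle, so that beams of different pulses are never parallel. The pulses of one window still form an arrangement. We keep the notation $\rho_\nu$, $N^\delta$ for the rotated objects; each $\rho_\nu k$ is within $\eta/8$ of its former value $q_{\nu,k}\in F$. Next, on $[\tau',2\tau']$ we replace $f$ by
\[
f_\beta=(1-\beta)f+\beta(P')^0,
\]
with $\beta>0$ small.

Lemma \ref{stab} now gives $w\in C([0,T];\Sc)$ with $w(0)=u_0$, which solves $Lw=f_\beta(w)$ on $[\tau',2\tau']$ and $Lw=N^\delta(t,w)$ at all other times. By making all the approximations fine enough, we have
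\begin{equation}\label{wv}
\sup_t\|w(t)-v(t)\|_{C^n(\R^d)}\le a\vk .
\end{equation}
The function $w$ does not depend on $\Lambda$ or $\lambda$.

\medskip
\noindent\emph{Step 4. The beams.}
Let $\ell_\nu=\lambda\Lambda^\nu$ and
\[
b_{\nu,k}=e^{i\ell_\nu\rho_\nu k\cdot x-i\ell_\nu^2|k|^2t}\,\alpha\Big(\frac y{\sqrt\lambda}\Big)\,W_{\nu,k}\Big(t,y,\frac{x\cdot e}{\ell_\nu}\Big),\qquad b=\sum_{\nu,k}b_{\nu,k}.
\]
From now on $\Lambda$ is large and fixed, and $o(1)$ refers to $\lambda\to\infty$, uniformly in $t$. By \eqref{Wsmall}, $\|b_{\nu,k}(t)\|\le C_0a\vk$. By \eqref{supp}, $b_{\nu,k}(t)$ is supported in
\[
\Sigma_{\nu,k}(t)=\big\{|y|\le2\sqrt\lambda,\ \ x\cdot e\in2\ell_\nu|k|(t-\supp\theta_\nu)\big\}.
\]
Put $R_\nu(t)=2\ell_\nu(t-t_\nu)$. The choice of $\delta$ gives, for large $\lambda$,
\begin{equation}\label{balls}
\Sigma_{\nu,k}(t)\subset R_\nu(t)\,B(q_{\nu,k},\eta/2)\qquad\text{if }\dist(t,J)\ge\tau'.
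\end{equation}
For such $t$ we have $|R_{\nu+1}|\ge\Lambda\tau'T^{-1}|R_\nu|$. So by Lemma \ref{geom} the balls $R_\nu(t)B(q_{\nu,k},\eta)$ belong to an arrangement of level $n+1$ whose sets $X_j$ miss $B(0,c\lambda)$, with $c>0$ independent of $\lambda$. In particular these balls are disjoint, and
\begin{equation}\label{bfar}
\|b(t)\|_\infty\le C_0a\vk\qquad\text{if }\dist(t,J)\ge\tau'.
\end{equation}

We claim that
\begin{equation}\label{ball}
\|b(t)\|_\infty\le C_0a\qquad\text{for all }t\in[0,T].
\end{equation}
Consider first one pulse. If $|t-t_\nu|\ge C_1\delta$, its beams have disjoint supports for large $\lambda$. Otherwise we replace each profile by the main term in \eqref{Wlin}, at a cost at most $a$. On $K_1$, and on $K_2$, the function $g_{\nu,k}$ does not depend on $k$, and $k\mapsto\theta_\nu(t-h/(2|k|))$ has variation at most $2$. Summation by parts and Lemma \ref{flat}(c) bound these two sums by $C_0a$.

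On $K_3$, at most one $g_{\nu,k}(x)$ is nonzero when $x$ is outside a bounded set independent of $\lambda$. Inside that set the time cutoffs equal $\theta_\nu(t)+o(1)$. There $k\mapsto g_{\nu,k}(x)$ has variation at most $2$, because the distance from $x$ to a line turning through less than a right angle changes monotonicity at most once. Lemma \ref{flat}(c) applies again. So each pulse is bounded by $C_0a$.

The main terms of the pulses with $t\in I_\nu$ are supported in the sets $X_j$ of one arrangement, so at most four of them overlap. A pulse with $t\notin I_\nu$ is supported in $\delta\ell_\nu/2\le|x|\le C(M,T)\ell_\nu$, and these annuli are disjoint for large $\Lambda$. This proves \eqref{ball}.

\medskip
\noindent\emph{Step 5. The Duhamel term.}
We show that on $[2\tau',T]$ the function $w+b$ has defect $o(1)$ in $\A$ for the equation $Lu=f(u)$. Removing the cutoffs $\alpha(y/\sqrt\lambda)$ changes $b$ and $Lb$ by $o(1)$ in $\A$, so we ignore them. By \eqref{prof},
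\begin{equation}\label{Lb}
Lb_{\nu,k}=e^{i\ell_\nu\rho_\nu k\cdot x-i\ell_\nu^2|k|^2t}\big(G_kW_k+\ell_\nu^{-2}\p_h^2W_k\big),
\end{equation}
and the last term is $o(1)$ in $\A$.

Expand $f(w+b)$ into finitely many monomials $e^{i\lambda\xi_0\cdot x-i\lambda^2\omega t}H_\lambda(t,x)$, where $\xi_0=\sum\pm\Lambda^\nu\rho_\nu k$ and $\omega=\sum\pm\Lambda^{2\nu}|k|^2$. The norm of the Duhamel integral of such a monomial is
\begin{equation}\label{osc}
\int_{\R^d}\Big|\int_t^Te^{it'(|\xi+\lambda\xi_0|^2-\lambda^2\omega)}\hat H_\lambda(t',\xi)\,dt'\Big|\,d\xi .
\end{equation}
There are two kinds of monomials.

(i) \emph{All factors are parallel beams.} They then belong to one pulse, and $H_\lambda=H(t,y,x\cdot e/\ell_\nu)$ with a fixed $H\in C([0,T];\Sc)$. By Lemma \ref{flat}(a),(b), the monomials with $\omega=|\xi_0|^2$ add up exactly to the main terms of \eqref{Lb}. For the others, substitute $\xi=\xi^\perp+\zeta e/\ell_\nu$ in \eqref{osc}. The amplitude becomes independent of $\lambda$. For fixed $(\xi^\perp,\zeta)$ the frequency in $t'$ is $\lambda^2(|\xi_0|^2-\omega)+O(1)$, and its modulus tends to infinity. By the Riemann-Lebesgue lemma, which is uniform in the endpoint $t$, and by dominated convergence, \eqref{osc} is $o(1)$.

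(ii) \emph{There is a factor $w$ or $\bar w$, or there are two non-parallel beams.} Then $H_\lambda$ is bounded in $\Sc$. It converges in $C([0,T];\A)$ to the function obtained by setting $h=0$ in every profile, and we may replace it by this limit. If $(\xi_0,\omega)\ne0$, the modulus of the frequency
\[
\lambda^2(|\xi_0|^2-\omega)+2\lambda\,\xi\cdot\xi_0+|\xi|^2
\]
tends to infinity for almost every $\xi$. So \eqref{osc} is again $o(1)$. Since $\Lambda$ is large, $(\xi_0,\omega)=0$ holds if and only if $\sum\pm k$ and $\sum\pm|k|^2$ vanish for each pulse separately. By \eqref{Ndelta}, the limits of these monomials add up to $N^\delta(t,w)=Lw$.

This proves the assertion. The function $w+b$ is bounded in $\A$ uniformly in $\lambda$. By Lemma \ref{stab} there is $u_\lambda\in C([2\tau',T];\Sc)$ with
\begin{equation}\label{ulam}
Lu_\lambda=f(u_\lambda),\qquad u_\lambda(T)=(w+b)(T),\qquad\|u_\lambda-w-b\|=o(1).
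\end{equation}

\medskip
\noindent\emph{Step 6. Derivatives at later times.}
Let $U_{\nu,k}$ solve $LU=f(U)$ with $U_{\nu,k}(T)=b_{\nu,k}(T)$. By \eqref{small} it exists on $[0,T]$ and is uniformly bounded. A Galilean transformation removes its carrier wave and makes $\Sigma_{\nu,k}(t)$ independent of $t$. The transformed data have Sobolev norms $O(\lambda^{1/2})$. Lemma \ref{loc} and \eqref{balls} show that, for $t\ge4\tau$, the $L^2$ norm of $U_{\nu,k}(t)$ outside $R_\nu(t)B(q_{\nu,k},\eta)$ is $O(\lambda^{-\gamma})$ for every $\gamma$.

These balls are disjoint, and they are at distance at least $c\lambda$ from the origin, while $w$ is a fixed Schwartz solution of $Lw=f(w)$ on $[4\tau,T]$. Hence on this interval $w+\sum U_{\nu,k}$ solves the equation up to an error $O(\lambda^{-\gamma})$ in $L^2$. This function and $u_\lambda$ are uniformly bounded and agree at time $T$. By Gronwall's inequality their difference is $O(\lambda^{-\gamma})$ in $L^2$. Therefore $u_\lambda-w=O(\lambda^{-\gamma})$ in $L^2(|x|\le2n)$, for every $\gamma$. Each Sobolev norm of $u_\lambda$ grows at most like a power of $\lambda$. By interpolation,
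\begin{equation}\label{smooth}
\|u_\lambda(t)-w(t)\|_{C^n(|x|\le n)}=o(1),\qquad4\tau\le t\le T.
\end{equation}
We set $v'=u_\lambda$ on $[3\tau',T]$.

\medskip
\noindent\emph{Step 7. Creation of the beams.}
On $[2\tau',3\tau']$ we have $\dist(t,J)\ge\tau'$ and $Lw=f(w)$. Let
\[
\phi_{\nu,k}=\frac{t-2\tau'}{\tau'}\,b_{\nu,k},\qquad\phi=\sum\phi_{\nu,k}.
\]
The profiles are decoupled at these times, so $Lb_{\nu,k}=f(b_{\nu,k})+o(1)$ in $\A$ by \eqref{Lb}. Consequently
\[
\|\phi_{\nu,k}\|+\|L\phi_{\nu,k}\|\le C_0a\vk/\tau'.
\]
By \eqref{param} and Lemma \ref{solve}, the equation $P'(\phi_{\nu,k},Z_{\nu,k})=L\phi_{\nu,k}$ has a solution $Z_{\nu,k}(t)$ of norm at most $\frac12$, supported in $\Sigma_{\nu,k}(t)$. It is continuous in $t$ by \eqref{Z}.

Split $[2\tau',3\tau']$ into finitely many intervals. By \eqref{balls}, we can take them so short that on each one, with left endpoint $t_0$, the sets $\Sigma_{\nu,k}(t)$ stay in the balls $R_\nu(t_0)B(q_{\nu,k},\eta)$. Together with the $Z_{\nu,k}$, the arrangement of Step 4 at time $t_0$ defines a nonlinearity $\overline N{}'$ of form (I) and level $n+1$. By (N3) inside the balls, and by (N2) outside them,
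\[
L\phi=\overline N{}'(t,\phi).
\]

The number of balls does not depend on $\lambda$. So by (N1) the coefficients of $\overline N{}'$ are bounded in $\B$ uniformly in $\lambda$. If $\tilde w$ is supported in $B(0,c\lambda)$, then (N2) gives $\overline N{}'(\tilde w+\phi)=f(\tilde w)+\overline N{}'(\phi)$. Since $w$ is within $o(1)$ of such a function in $\A$,
\[
L(w+\phi)=\overline N{}'(t,w+\phi)+o(1)\quad\text{in }\A .
\]
At time $3\tau'$ we have $v'=w+\phi+o(1)$ by \eqref{ulam}. Lemma \ref{stab} therefore extends $v'$ to $[2\tau',3\tau']$ as a Schwartz solution of $Lv'=\overline N{}'(t,v')$, with $\|v'-w-\phi\|=o(1)$. In particular the remainder $\varrho=(v'-w)(2\tau')$ belongs to $\Sc$, and $\|\varrho\|=o(1)$.

\medskip
\noindent\emph{Step 8. Creation of the remainder.}
Set $v'=w$ on $[0,\tau']$, and
\[
v'=w+\frac{t-\tau'}{\tau'}\,e^{i(t-2\tau')\Delta}\varrho\qquad\text{on }[\tau',2\tau'].
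\]
On the latter interval $H=\beta^{-1}(Lv'-f_\beta(v'))$ is continuous into $\Sc$, and $\|H\|=o(1)$. Define $Z(t)$ by \eqref{Z} at level $n+1$, with $v'(t)$ in place of $\phi$. Then
\[
Lv'=(1-\beta)f(v')+\beta P'(v',Z).
\]
The denominator in \eqref{Z}, evaluated at $w(t)$, lies in $\C\oplus\A$ and is bounded away from zero. By Wiener's lemma it is invertible in this algebra. The set of values $w(t)$ is compact in $\A$ and $\|v'-w\|=o(1)$, so the inverses of the denominators at $v'(t)$ are uniformly bounded in $\C\oplus\A$. Hence $\|Z\|=o(1)$, and for large $\lambda$ the equation has form (II).

Thus $v'$ is a solution of level $n+1$. At all times $\|v'-w\|_\infty\le\|b\|_\infty+o(1)$. Estimates \eqref{est1} and \eqref{est2} follow from \eqref{wv}, \eqref{bfar}, \eqref{ball} and \eqref{smooth}.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{MT}]
Choose $\tau_1\le\min\{1,\varepsilon/4\}$ so small that the IVP \eqref{IVP} has a solution $V\in C([0,3\tau_1];\Sc)$. Let $\chi(t)$ be smooth, equal to $1$ for $t\le\tau_1$ and to $0$ for $t\ge2\tau_1$. Put
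\[
v_1=\chi V+(1-\chi)v .
\]
For a large integer $M$, take
\[
M_n=M^n,\qquad a_1=M^{1/8},\qquad a_n=M^{-n/(16p)}\quad(n\ge2).
\]
Then $a_n\vk_n\le M^{-3n/8}$, while \eqref{mu} gives
\[
\tau_{n+1}\mu_{n+1}a_{n+1}^p\ge c\,\tau_1\,4^{-n}(n\log M)^{-m-1}M^{-n/8}.
\]
So \eqref{param} holds for all $n$ once $M$ is large. Also $\mu_1a_1\to\infty$ as $M\to\infty$. For large $M$, Lemma \ref{solve} with $\phi=v_1(t)$ and $H=Lv_1(t)$ shows that $v_1$ is a solution of level $1$, of form (II) with $\beta=1$.

Proposition \ref{step} produces solutions $v_n$ of every level. Since $\sum a_n<\infty$, by \eqref{est1} they converge in $C([0,T];C_0)$ to a function $u$ with $u(0)=u_0$. By \eqref{est2}, all their $x$-derivatives converge uniformly on compact subsets of $(0,T]\times\R^d$. Each $v_n$ solves $Lv_n=f(v_n)$ for $t\ge3\tau_n$, so $u$ solves this equation for $t>0$. The equation then shows that $u$ is smooth in $t$ as well. Finally, $v_1=v$ for $t\ge\varepsilon$, and for these times
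\[
\|u(t)-v(t)\|_\infty\le C_*\sum_{n\ge1}M^{-3n/8}\le\varepsilon
\]
if $M$ is large.

By \eqref{small}, every Schwartz function which is small in $\A$ is the final value $v(T)$ of a Schwartz solution on $[0,T]$. All these functions lie in the closure in $C_0$ of the set of final values of classical solutions with datum $u_0$. That set is therefore infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT0}]
We repeat the argument with $V=0$, $\tau_1=\min\{1,T/4\}$ and $a_1=M^{-1/(16p)}$. Condition \eqref{param} still holds. Let $v$ be the Schwartz solution with $v(T,x)=M^{-1/8}e^{-|x|^2}$. By \eqref{small},
\[
\|v_1\|+\|Lv_1\|=O(M^{-1/8}),
\]
which is smaller than $c_*\mu_1a_1^p$ for large $M$. So $v_1$ is again a solution of level $1$. The limit $u$ is a classical solution with $u(0)=0$. By \eqref{est1}, $\sup|u|=O(M^{-1/(16p)})$. By \eqref{est2},
\[
u(T,0)=M^{-1/8}+O(M^{-3/8})\ne0 .\qedhere
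\]
\end{proof}

\end{document}
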